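\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{define}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\HH}{\mathbb H}
\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\OO}{\mathcal O}
\newcommand{\HG}{\mathcal H}
\newcommand{\vol}{\mathrm{Vol}}
\newcommand{\tr}{\mathrm{tr}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\begin{document}
\title{The smallest hyperbolic $4$--orbifold}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We solve Siegel's minimal volume problem in dimension four. Every hyperbolic $4$--orbifold has volume at least $\pi^2/10800$, and only the Coxeter simplex $[5,3,3,3]$ attains this value. We deduce the sharp four-dimensional form of Hurwitz's bound on symmetry groups.
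\end{abstract}
\maketitle

\section{Introduction}

The search for the hyperbolic orbifold of least volume in a given dimension goes back to Siegel, who settled dimension $2$ in 1945 \cite{Si}. The answer there is the $(2,3,7)$ triangle, of area $\pi/42$. Dimension $3$ took more than sixty further years, and was completed by Gehring, Marshall, and Martin \cite{GM2,MM}. Since then, Atkinson and Futer have found the minimizers in several families of $3$--orbifolds with restricted local groups \cite{AF,AF2}; see Futer and Shalen \cite{FS} for recent progress on their conjecture about link orbifolds. Siegel's problem itself has remained open in every dimension above $3$. This paper solves it in dimension $4$.

\begin{define}
A \emph{hyperbolic $4$--orbifold} is a quotient $\OO=\HH^4/\Gamma$ by a discrete group of isometries, which may reverse orientation. The point stabilizers of $\Gamma$ are its \emph{local groups}. When $\OO$ is compact, its Euler characteristic is $\chi(\OO)=\sum_c(-1)^{\dim c}/|\Gamma_c|$, summed over the cells of a triangulation adapted to the singular locus. The Gauss--Bonnet theorem gives $\vol(\OO)=\frac{4\pi^2}{3}\chi(\OO)$.
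\end{define}

The non-compact case is known \cite{HK}, and we rely on it.

\begin{theorem}[Hild--Kellerhals]\label{thm:cusped}
A non-compact hyperbolic $4$--orbifold has volume at least $\pi^2/1440$.
\end{theorem}

Compact orbifolds can be smaller. Let $\Delta$ be the Coxeter group $[5,3,3,3]$. This is the symmetry group of the tiling of $\HH^4$ by regular $120$--cells with dihedral angle $2\pi/3$, and its quotient is a simplex with $\chi=1/14400$. Belolipetsky proved that the orientation-preserving subgroup $\Delta^+$ gives the smallest orientable \emph{arithmetic} $4$--orbifold \cite{B1}, and a folklore conjecture says that the minimizer is arithmetic in every dimension \cite[Section 5]{B2}. Without arithmeticity, the best published bound known to us for orientable $4$--orbifolds is that of Adeboye and Wei, $2.93\times10^{-13}$ \cite{AW}. (A note on the problem by Kellerhals was withdrawn \cite{Ke}.) We prove the sharp statement.

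\begin{theorem}\label{thm:main}
Every hyperbolic $4$--orbifold $\OO$ satisfies $\vol(\OO)\geq\pi^2/10800$, with equality if and only if $\OO=\HH^4/\Delta$. If $\OO$ is orientable, then $\vol(\OO)\geq\pi^2/5400=0.001827...$, with equality if and only if $\OO=\HH^4/\Delta^+$.
\end{theorem}

Dividing a manifold by its isometry group turns this into an analogue of the $84(g-1)$ theorem. The examples with equality come from torsion-free normal subgroups of finite index in $\Delta$.

\begin{corollary}
A finite-volume hyperbolic $4$--manifold $M$ has at most $14400\,\chi(M)$ isometries. Infinitely many closed manifolds attain this bound.
\end{corollary}

As in \cite[Section 2]{AF}, we use collar estimates to restrict the torsion of an orbifold of small volume. In dimension $4$, such restrictions can finish the problem, because they bound the denominator of $\chi$. Let $\HG\subset SO(4)$ be the orientation-preserving symmetry group of the $600$--cell, of order $7200$.

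\begin{theorem}\label{thm:local}
Let $\OO$ be a compact orientable hyperbolic $4$--orbifold with $\chi(\OO)\leq1/7200$. If $\HG$ is not a local group of $\OO$, then the order of every local group divides $5040$.
\end{theorem}

The conclusion makes $\chi(\OO)$ a positive multiple of $1/5040$, contrary to the hypothesis. So $\HG$ must occur, and this identifies $\OO$. We never need to understand short geodesics, or isolated fixed points of order $7$.

\subsection*{Organization}
Section \ref{sec:packing} collects packing estimates for the orbit of a point and of a fixed plane. Section \ref{sec:120} treats orbifolds containing $\HG$, and derives Theorem \ref{thm:main} from Theorem \ref{thm:local}. In Section \ref{sec:reduction}, we go through the finite subgroups of $SO(4)$ and reduce Theorem \ref{thm:local} to nine types of cyclic or dihedral groups. Section \ref{sec:high} eliminates eight of them by studying paths of length two and three in an orbit. The last type also requires a Galois argument, and occupies Appendix \ref{sec:eleven}.

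No computer search is involved. Numerical bounds are rounded in the safe direction. Those asserted on an interval or a polytope can be checked at its vertices, by convexity or monotonicity, or by maximizing a quadratic.

\section{Packing and collar estimates}\label{sec:packing}

From now on, $\Gamma$ is cocompact and orientation-preserving, and $\chi=\chi(\HH^4/\Gamma)\leq1/7200$. We use the hyperboloid model in $\RR^{4,1}$. An isometry of $\HH^4$ is a \emph{rotation} if its fixed set is a $2$--plane.

\begin{define}
Fix $o\in\HH^4$, with local group $G\subset SO(4)$. Let $D$ be the least distance between distinct points of $\Gamma o$, and set
$$C=\cosh D,\qquad S=\sinh D,\qquad t_0=C/(C+1)>1/2.$$
Two points of $\Gamma o$ are \emph{neighbors} if they lie at distance $D$. A neighbor of $o$ has the form $o'=Co+Sv$, where the unit tangent vector $v$ is its \emph{direction}. Given $o'$, we write $W\cong\RR^3$ for the orthogonal complement of $o$ and $o'$, and $E\subset SO(W)$ for the subgroup of $\Gamma$ fixing both points.
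\end{define}

By the law of cosines, the directions of two distinct neighbors of $o$ satisfy
\begin{equation}\label{eq:kiss}
\ip uv\leq t_0,
\end{equation}
with equality exactly when the two points are neighbors of each other. This bounds $C$ from below. An upper bound comes from a hyperbolic version of Blichfeldt's packing argument \cite{Bl}.

\begin{lemma}\label{lem:blich}
Let $k=\sqrt C$. Then $|G|\geq\Phi(C):=1440\,(k-1)^2(k^2+3k+1)/(k+1)$. In particular:
\begin{center}\small
\begin{tabular}{|c|cccccccccc|}\hline
$|G|\leq$&11&13&22&26&32&38&46&100&300&576\\\hline
$C<$&1.114&1.124&1.16&1.1737&1.194&1.22&1.24&1.36&1.618&2\\
$t_0<$&.527&.5292&.5371&.54&.545&.55&.554&.577&.6181&2/3\\\hline
\end{tabular}
\end{center}
\end{lemma}

\begin{proof}
Given $p\in\HH^4$, let $o_i$ be the orbit points with $c_i=\cosh d(p,o_i)<k$. Put $\lambda_i=k-c_i$, $\Lambda=\sum\lambda_i$ and $Q=\sum\lambda_i^2$. The reverse Cauchy--Schwarz inequality for $p$ and $\sum\lambda_io_i$ gives
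$$(k\Lambda-Q)^2=\Big(\sum\lambda_ic_i\Big)^2\geq-\sum\lambda_i\lambda_j\ip{o_i}{o_j}\geq C\Lambda^2-(C-1)Q.$$
Hence $\sum(C-c_i^2)=2k\Lambda-Q\leq C-1$. Integrating over a fundamental domain, we get
$$(C-1)\frac{4\pi^2}{3}\chi\geq\frac{2\pi^2}{|G|}\int_1^k(k^2-u^2)(u^2-1)\,du=\frac{4\pi^2}{15|G|}(k-1)^3(k^2+3k+1).\qedhere$$
\end{proof}

\begin{lemma}\label{lem:polygon}
Let $o'$ be a neighbor of $o$, with direction $v$.
\begin{enumerate}
\item Suppose $Gv$ contains $n\geq7$ equally spaced points of a great circle. Then $|G|>48n$. Moreover, $|G|>1390$ if $n\geq8$, and $|G|>600n$ if $n\geq10$.
\item Suppose a plane $\Pi$ contains $o$ and $o'$, and that elements of $\Gamma$ turn $\Pi$ through $2\pi/n$ about each of these points, where $n\in\{4,5,6\}$. Then $|G|>300$.
\end{enumerate}
\end{lemma}

\begin{proof}
In (1), we have $C\geq C_n=\cos\frac{2\pi}n/(1-\cos\frac{2\pi}n)$ by \eqref{eq:kiss}. Since $\sqrt{C_n}/n$ increases with $n$, so does $\Phi(C_n)/n$. Finally, $\Phi(C_7)>337$, $\Phi(C_8)>1390$ and $\Phi(C_{10})>6000$.

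In (2), repeated turning produces a regular polygonal path in $\Pi$ with vertices in $\Gamma o$, sides $D$ and angles $2\pi/n$. If it is not inscribed in a circle, then $\cosh\frac D2\sin\frac\pi n\geq1$. Otherwise, the minimality of $D$ makes it a convex $j$--gon, with $\cosh\frac D2\sin\frac\pi n=\cos\frac\pi j$ and $\frac1j+\frac1n<\frac12$. The right-angled pentagon has the shortest side, so $C\geq(1+\sqrt5)/2>1.618$.
\end{proof}

A neighbor of $o$ other than $o'$ has direction $(1-\ell)v+w$, where $w\in W$ and $|w|^2=\ell(2-\ell)$. We call $(\ell,w)$ its \emph{coordinates}. Exchanging the roles of $o$ and $o'$ assigns coordinates to the neighbors of $o'$ other than $o$.

\begin{lemma}\label{lem:second}
Let $p\neq o$ be a neighbor of $o'$, with coordinates $(\ell',w')$.
\begin{enumerate}
\item If a neighbor of $o$ other than $p$ has coordinates $(\ell,w)$, then $\ip w{w'}\leq C\ell\ell'$.
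\item The unit vector from $o$ toward $p$ is $u=U/|U|$, where $U=C\ell'v+w'$ and $|U|^2=\ell'(2-\ell'+C^2\ell')$. If $p$ is not a neighbor of $o$, then for $g\in G$,
$$\ip{gv}u\leq\beta_1:=\frac{C\ell'}{|U|},\qquad\text{and}\qquad\ip{gu}u\leq\beta_2:=1-\frac1{(C+1)|U|^2}\ \text{ unless }gu=u.$$
Both $\beta_1$ and $\beta_2$ increase with $C$ and with $\ell'$.
\end{enumerate}
\end{lemma}

\begin{proof}
The unit vector from $o'$ toward $o$ is $-(So+Cv)$, so $p=(1+S^2\ell')o+SU$. Its distance $d$ from the neighbor in (1) satisfies $\cosh d=C+S^2(C\ell\ell'-\ip w{w'})$. Since $d\geq D$, we get (1), which is equivalent to the bound $\beta_1$. The bound $\beta_2$ expresses $d(p,gp)\geq D$.
\end{proof}

The next result adapts the collar estimate of Gehring and Martin for axes of order at least $7$ \cite{GM1}; compare \cite[Lemma 2.3]{AF}.

\begin{proposition}\label{prop:planes}
Every rotation in $\Gamma$ has order at most $6$.
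\end{proposition}

\begin{proof}
Suppose the pointwise stabilizer of a plane $\Pi$ has order $m\geq7$, and let $g$ be its rotation through $\theta=2\pi/m$. The translates of $\Pi$ form a locally finite family. Hence the stabilizer of $\Pi$ acts on it cocompactly, with quotient area at least $\pi/42$ \cite{Si}.

Under $SO(4)\to SO(3)\times SO(3)$, a rotation of order $m$ has order $m$ in each factor. A finite subgroup of $SO(3)$ has at most one axis of order $\geq7$. So if two translates of $\Pi$ meet, their rotations lie in one maximal torus, and their normal $2$--planes in $\RR^{4,1}$ are orthogonal. In particular, no three translates meet pairwise.

Let $2r>0$ be the least distance between disjoint translates, attained by $\Pi$ and $\Pi'$ at the unique point $p\in\Pi'$. Then $g\Pi'\neq\Pi'$, because $gp\neq p$. Suppose $g\Pi'$ meets $\Pi'$, so that $\ip n{gn'}=0$ for all $n,n'$ in the normal plane of $\Pi'$. Write $g=1+(\cos\theta-1)P+(\sin\theta)JP$, where $P$ projects to the normal plane of $\Pi$ and $J$ is a quarter-turn. The symmetric part of our identity says that $P$ is injective on the normal plane of $\Pi'$. The antisymmetric part says that it is not.

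Thus $g\Pi'$ and $\Pi'$ are disjoint, and $d(p,gp)\geq2r$. This gives $\cosh r\geq1/(2\sin\frac\pi m)$. The open $r$--neighborhoods of the translates cover each point at most twice, so
$$\chi\geq\frac3{4\pi^2}\cdot\frac12\cdot\frac\pi{42}\cdot\frac{2\pi}m\cdot\frac{\cosh^3r-1}3=\frac{\cosh^3r-1}{168m}>0.0004,$$
contrary to $\chi\leq1/7200$.
\end{proof}

\section{The $120$--cell}\label{sec:120}

Here we show that the local group $\HG$ determines the orbifold. Identify $\RR^4$ with the quaternions, and write $Q_8$, $2T$, $2O$, $2I$ for the quaternion and binary polyhedral groups. The vertices of the $600$--cell form $2I$, and $\HG$ consists of the maps $v\mapsto lvr^{-1}$ with $l,r\in2I$.

\begin{proposition}\label{prop:120}
If $G=\HG$, then $\chi=1/7200$ and $\Gamma$ is conjugate to $\Delta^+$.
\end{proposition}

\begin{proof}
Let $\varphi=(1+\sqrt5)/2$. Every orbit of $2I$ contains a regular decagon, so \eqref{eq:kiss} gives $\cosh\frac D2\geq\varphi$, and $C>4.236$. Let $P$ be the regular $120$--cell centered at $o$, with facet normals $2I$ and inradius $\rho$ given by $\cosh\rho=\varphi$. Its dihedral angle is $2\pi/3$, so it is a tile for $\Delta$, and
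$$\vol(P)=\tfrac{4\pi^2}3\big(1-\tfrac{120}2+\tfrac{720}3-\tfrac{1200}4+\tfrac{600}5\big)=\tfrac{4\pi^2}3.$$
The covering radius of $2I\subset S^3$ has cosine $\varphi^2/\sqrt8>0.9256$. Hence the circumradius $\rho'$ of $P$ satisfies $\tanh\rho'<0.85$.

We claim that the Dirichlet cell of $o$ contains $P$. Consider an orbit point at distance $d>0$ from $o$, along a unit vector $u$. If $u\in2I$, its bisector misses the interior of $P$ because $d\geq2\rho$. Otherwise $u$ does not normalize $2I$, so $Gu$ contains two distinct cosets of $2I$. It therefore contains distinct vectors with inner product above $0.9256$. Thus $0.0744\sinh^2d\geq C-1$, which gives $\tanh\frac d2>0.859$. This bisector also misses $P$, proving the claim.

The Dirichlet cell has volume $7200\cdot\frac{4\pi^2}3\chi\leq\vol(P)$, so it equals $P$ and $\chi=1/7200$. The Dirichlet tiling is face-to-face, hence is the regular tiling by copies of $P$. So $\Gamma\subset\Delta^+$, and the two groups have the same covolume.
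\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}, given Theorem \ref{thm:local}]
Suppose $\OO$ is orientable and $\vol(\OO)\leq\pi^2/5400$. Then $\OO$ is compact by Theorem \ref{thm:cusped}, and $0<\chi(\OO)\leq1/7200$. Thus $5040\,\chi(\OO)$ is not an integer, and Theorem \ref{thm:local} shows that $\HG$ is a local group. By Proposition \ref{prop:120}, $\OO=\HH^4/\Delta^+$.

If $\OO$ is non-orientable and $\vol(\OO)\leq\pi^2/10800$, its orientation cover is therefore $\HH^4/\Delta^+$. The group of $\OO$ normalizes $\Delta^+$, so it permutes the points with local group $\HG$. These are the centers of the tiles. Hence this group is $\Delta$.
\end{proof}

\section{Reduction to nine types}\label{sec:reduction}

For the rest of the paper, we assume in addition that $\HG$ is not a local group of $\Gamma$. This section narrows down the local groups that could violate Theorem \ref{thm:local}.

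\begin{define}
We say that $G$ has \emph{type} $(N,q)$ if the following hold in suitable orthonormal coordinates $(z_1,z_2)\in\mathbb C^2$. The group $A$ generated by $\mathrm{diag}(\zeta,\zeta^q)$, where $\zeta=e^{2\pi i/N}$, has index at most $2$ in $G$. Any other element of $G$ has the form $(z_1,z_2)\mapsto(\lambda\bar z_1,\mu\bar z_2)$. Finally, the direction of every neighbor of $o$ has both coordinates nonzero.

We abbreviate $\mathrm{diag}(\zeta^j,\zeta^k)$ to $[j,k]$.
\end{define}

\begin{theorem}\label{thm:nine}
If $|G|$ does not divide $5040$, then $G$ has one of the types
$$(11,2),\ (11,3),\ (13,3),\ (13,5),\ (16,4),\ (16,6),\ (17,4),\ (17,5),\ (19,4).$$
When $N=16$, we have $|G|=32$.
\end{theorem}

We use the standard description of finite subgroups of $SO(4)$ \cite[Chapter 4]{CS}. Write $(l,r)$ for the map $v\mapsto lvr^{-1}$. Let $G_L,G_R\subset SO(3)$ be the two projections of $G$, and set $K_L=\{l:(l,1)\in G\}$ and $K_R=\{r:(1,r)\in G\}$. With bars denoting images in $SO(3)$,
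$$|G|=|G_L||K_R|=|G_R||K_L|,\qquad G_L/\bar K_L\cong G_R/\bar K_R.$$
Lemma \ref{lem:polygon}(1) applies whenever $K_L$ or $K_R$ has an element of order $n\geq7$. We first dispose of two configurations involving the prime $2$.

\begin{lemma}\label{lem:Q8}
The groups $K_L$ and $K_R$ are not both isomorphic to $Q_8$.
\end{lemma}

\begin{proof}
If they are, then $|G|\leq192$, so $t_0<0.6181$. Let $v$ be the direction of a neighbor. The numbers $\ip{lv}{vr}$, for $l,r\in\{i,j,k\}$, form an orthogonal matrix. By \eqref{eq:kiss}, each entry is $\pm1$ or has absolute value below $0.6181$. If no entry were $\pm1$, the three terms in the inner product of two rows would have absolute values between $0.235$ and $0.383$, and could not sum to zero. So one entry is $\pm1$. Since $t_0<1/\sqrt2$, the matrix is a signed permutation.

It follows that $V=E\cap K_LK_R$ is a normal Klein four-subgroup of $E$. Its involution $(l,r)$ fixes the plane spanned by $v$ and $lv$, on which $(l,1)$ acts as a quarter-turn. The same reasoning at $o'$ gives a normal four-subgroup $V'\subset E$. As $SO(3)$ does not contain $\ZZ_2^4$, the groups $V$ and $V'$ share an involution. Its fixed plane contradicts Lemma \ref{lem:polygon}(2).
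\end{proof}

\begin{lemma}\label{lem:32}
If $|G|=32$, then $-1\notin G$.
\end{lemma}

\begin{proof}
Suppose $-1\in G$. By Proposition \ref{prop:planes}, $|E|\leq8$, so $|Gv|\geq4$. If $|Gv|=4$, this orbit spans a plane, on which $G$ acts with image of order at most $8$ and cyclic kernel of order at most $4$. So the image contains a quarter-turn, and the kernel is the unique $\ZZ_4$ in the dihedral group $E$. The same holds at $o'$, for the same plane, contradicting Lemma \ref{lem:polygon}(2). Hence $|Gv|\geq8$.

Let $o',o''$ be neighbors of $o$ at an angle $\theta\leq90^\circ$. Let $\gamma$ be the product of the point reflections in $o'$, $o$, $o''$, in this order. In the plane of these points, $\gamma$ is a product of three half-turns, with absolute trace $2S^2\sin\theta$ in $SL_2(\RR)$ \cite[Section 11.5]{Be}. Since $S^2<0.4257$, it turns the plane through $2\delta$ about a point $p$, where $\cos\delta=S^2\sin\theta$. Thus $\gamma^2$ is a rotation of $\HH^4$ through $4\delta$. Proposition \ref{prop:planes} leaves only $\delta=67.5^\circ$, $72^\circ$ or $75^\circ$.

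The points $o,o',o''$ are the midpoints of the sides of an isosceles triangle with apex $p$. Solving this triangle for $r=d(p,o')=d(p,o'')$ and $\phi=\angle o'po''$ gives
$$\cosh r=\frac C{\sin\delta},\qquad\sin^2\frac\phi2=\frac{\sin^2\delta\,\sin^2(\theta/2)}{1+\cos\delta\sin\theta}.$$
In particular $\phi\leq\delta$, with equality only if $\theta=90^\circ$. Also
$$\frac{\sinh^2(D/2)}{\sinh^2r}\geq\frac{1-\cos\delta}{2(C+1)}>0.14,$$
so orbit points on the circle of radius $r$ about $p$ are more than $43^\circ$ apart. This excludes $\delta=75^\circ$, where $\gamma$ has order $12$ on the plane. If $\delta=67.5^\circ$, it forces $\phi$ to be a multiple of $45^\circ$; but then $\theta>64^\circ$ and $49^\circ<\phi\leq67.5^\circ$. So $\delta=72^\circ$. Now $\phi$ must be a multiple of $72^\circ$, whence $\theta=90^\circ$ and $S^2=\cos72^\circ$.

Thus $Gv$ consists of an orthonormal basis and its negative. In the corresponding Klein coordinates, consider the cube $|x_i|\leq\tanh D$. It is compact because $4\tanh^2D<0.95$, and its dihedral angles are $72^\circ$. The rotations $\gamma^2$ have order $5$ and fix the planes $x_i=x_j=\tanh D$. So the local group at a vertex of the cube contains the order $5$ rotations about all six edges of a cell of the $600$--cell. The group they generate contains the stabilizers in $\HG$ of two adjacent vertices, hence equals $\HG$. As $\HG$ is a maximal finite subgroup of $SO(4)$, this contradicts our assumption.
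\end{proof}

\begin{lemma}\label{lem:polyhedral}
If $G_L$ or $G_R$ is tetrahedral, octahedral or icosahedral, then $|G|$ divides $5040$.
\end{lemma}

\begin{proof}
We may assume that $G_L$ is polyhedral, and that $|G_R|\leq|G_L|$ if $G_R$ is too. Let $n$ be the largest order of an element of $K_R$. Then $|K_R|\leq2n$, unless $K_R$ is $2T$, $2O$ or $2I$. If $\bar K_L$ is trivial, then $G_R\cong G_L$, and $|G|$ divides $48$ or $120$. So assume $\bar K_L$ is nontrivial.

If $G_L$ is icosahedral, then $K_L=2I$, and $|G|>6000$ by Lemma \ref{lem:polygon}(1). Since $G\neq\HG$, we get $n>50$ and $|G|\leq120n$, contradicting the same lemma.

Otherwise $|G|\leq24|K_R|$ and $K_R\neq2I$, so Lemma \ref{lem:polygon}(1) forces $n\leq6$. Then $|G|$ divides $120$ or $576$, and it suffices to show that $32\nmid|G|$. Suppose $32$ divides $|G|$. Then $|K_R|\in\{4,8,12,24\}$. Also $K_L$ is $Q_8$ or $2T$, since it has no element of order $8$.

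Suppose $K_L$ or $K_R$ is $2T$. Its orbits are $24$--cells, of covering radius $45^\circ$. Since $t_0<2/3$, the directions of the neighbors of $o$ form a single $24$--cell, and likewise at $o'$. As $t_0>1/2$, the two points have no common neighbor. For each of them, the eight neighbors with $\ell=1/2$ have vectors $w/\ell$ forming a cube congruent to $(\pm1,\pm1,\pm1)$. For a unit vector $e$, the mean of $|\pm e_1\pm e_2\pm e_3|$ is at least $\max|e_i|$ and at least $\frac12\sum|e_i|$, hence at least $1/\sqrt2$. Apply this to the three axes of one cube, averaging over the vertices of the other. We find a vertex of each with inner product at least $3/\sqrt2>2>C$, contradicting Lemma \ref{lem:second}(1).

By Lemma \ref{lem:Q8}, we are left with $K_L=Q_8$ and $|K_R|\in\{4,12\}$. Then $G_L$ is octahedral and $G_R/\bar K_R\cong S_3$. This forces $G_R$ to be dihedral of order $12$, with $K_R=\langle e\rangle$ of order $4$. Hence $|G|=96$ and $t_0<0.577$. The coordinates of the imaginary unit quaternion $e'=vev^{-1}$ are inner products between vectors of $Gv$, and one has absolute value at least $1/\sqrt3$. By \eqref{eq:kiss}, $e'\in Q_8$. Now $G$ contains $(l,\exp(2\pi e/3))$ for all $l$ in a nontrivial coset of $Q_8$ in $2T$. One of these elements has $\ip{gv}v=\mathrm{Re}\,(l\exp(-2\pi e'/3))=(1+\sqrt3)/4$, which contradicts \eqref{eq:kiss}.
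\end{proof}

In the remaining case, $G_L$ and $G_R$ are cyclic or dihedral. Then $G$ normalizes a maximal torus, which contains all rotations in $G$ of order at least $3$. We take this torus to be diagonal, let $A$ be its intersection with $G$, and put $N=|A|$. The quotient $G/A$ embeds in the Weyl group $\ZZ_2^2$, generated by complex conjugation and the coordinate swap. For a unit vector $v=(v_1,v_2)$, set $x=|v_1|^2$ and $y=1-x$. An element $g\in A$ with angles $(\theta_1,\theta_2)$ has
$$t_g:=\ip{gv}v=x\cos\theta_1+y\cos\theta_2.$$

\begin{lemma}\label{lem:toral}
We have $N\leq24$. If the direction of some neighbor has $xy=0$, then $N\leq6$ or $N\in\{8,9,10,12,15,18\}$.
\end{lemma}

\begin{proof}
Suppose $v$ lies in a coordinate plane $\Pi$. Then $N=mn$, where $m\leq6$ elements fix $\Pi$ pointwise and $Av$ is a regular $n$--gon. As $|G|\leq24n$, Lemma \ref{lem:polygon}(1) gives $n\leq6$. If $m\geq3$, the pointwise stabilizer of $\Pi$ in $\Gamma$ lies in the tori at both $o$ and $o'$. Then $\Pi$ is also a coordinate plane at $o'$, with the same $m$ and $n$, and Lemma \ref{lem:polygon}(2) gives $n\leq3$. This yields the stated list.

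Now suppose $xy\neq0$ and $N\geq25$. Give the plane of angles the norm $x\theta_1^2+y\theta_2^2$. The angles of $A$ form a lattice of covolume at most $2\pi^2/N$. By Hermite's bound, it has a nonzero vector of length at most $\theta$, where $\theta^2=4\pi^2/(\sqrt3N)$. If this vector lies in $2\pi\ZZ^2$, then $4\pi^2x\leq\theta^2$, say. In that case the pigeonhole principle provides a nontrivial element with $|\theta_1|\leq\pi$ and $|\theta_2|\leq2\pi/N$, again of length at most $\theta$. Either way $t_0\geq\cos\theta$, so $C\geq2/\theta^2-5/6$. This gives $\sqrt C-1\geq0.0332\sqrt N$, and then $\Phi(C)\geq3890(\sqrt C-1)^2>4N\geq|G|$, which is impossible.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:nine}]
By the last two lemmas, either $N\in\{11,13,17,19,22,23\}$ or $|G|\in\{32,64,96\}$.

Suppose $|G|$ is $64$ or $96$. Then $N$ is $16$ or $24$, and $G/A$ is the whole Weyl group. Let $A_\pm\subset A$ be the subgroups where $\theta_2=\pm\theta_1$. Their orders satisfy $n_\pm\leq6$ by Lemma \ref{lem:polygon}(1). Multiplying or dividing an element by its swap defines homomorphisms $A\to A_\pm$ with kernels $A_\mp$. So $N$ divides $n_+n_-$, which means that $N=n_+n_-$ and both maps are onto. Since $A_+A_-$ has index $2$ and maps to the squares, $A$ contains the element with angles $(\pi/n_++\pi/n_-,\ \pi/n_+-\pi/n_-)$.

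If $N=24$, this element or its swap has $t_g\geq\cos\frac\pi4\cos\frac\pi6>0.61$, contradicting \eqref{eq:kiss}. If $N=16$, then $A$ is generated by $\mathrm{diag}(i,1)$ and $\mathrm{diag}(1,i)$. The group $G$ contains a map $(z_1,z_2)\mapsto(\lambda z_2,\mu z_1)$ whose square lies in $A$. After multiplying by an element of $A$, we have $\lambda\mu=-1$. This map and $\mathrm{diag}(i,-i)$ generate $Q_8\subset SU(2)$. Conjugating by $z_2\mapsto\bar z_2$ gives the same conclusion in the other factor of $SO(4)$. Thus $K_L\cong K_R\cong Q_8$, contradicting Lemma \ref{lem:Q8}.

If $|G|=32$, then $-1\notin A$ by Lemma \ref{lem:32}. So $A$ has just one involution, which is not swap-invariant. Hence $A$ is cyclic of order $16$, generated by $[1,q]$ with $q$ even.

In every remaining case, $A$ is generated by some $[1,q]$, and all neighbors have $xy\neq0$. A change of coordinates replaces $q$ by $-q$, or by $q^{-1}$ when this exists. Proposition \ref{prop:planes} excludes $2q\equiv0$, and Lemma \ref{lem:polygon}(1) excludes $q\equiv\pm1$. Therefore $A$ is not swap-invariant, $G$ has type $(N,q)$, and $t_0<0.554$. By \eqref{eq:kiss}, no nontrivial $[j,k]\in A$ has $|j|,|k|\leq2N/13$. This leaves the nine types in the statement and the eight below. For each of the eight, one of the two listed elements has $t_g>0.56$, whatever the value of $x$.
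\begin{center}\small
\begin{tabular}{|cccccccc|}\hline
$(17,3)$&$(19,3)$&$(19,7)$&$(22,4)$&$(22,5)$&$(22,6)$&$(23,4)$&$(23,5)$\\\hline
$[1,3]$&$[1,3]$&$[3,2]$&$[1,4]$&$[1,5]$&$[1,6]$&$[1,4]$&$[1,5]$\\
$[6,1]$&$[6,-1]$&$[2,-5]$&$[5,-2]$&$[4,-2]$&$[4,2]$&$[6,1]$&$[4,-3]$\\\hline
\end{tabular}
\end{center}
So these eight types contradict \eqref{eq:kiss}.
\end{proof}

\section{Cone points of high order}\label{sec:high}

We now suppose that $G$ has one of the nine types, and prove the following.

\begin{theorem}\label{thm:eight}
The group $G$ has type $(11,3)$.
\end{theorem}

Together with Theorems \ref{thm:nine} and \ref{thm:eleven}, this proves Theorem \ref{thm:local}. The argument has three steps:
\begin{enumerate}
\item Two $A$--orbits of neighbors do not fit around $o$. So an element of $\Gamma$ exchanges $o$ and $o'$. The same device appears in Adams's work on cusps \cite{Ad}.
\item Apart from one exception, $o$ and $o'$ have no common neighbor.
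\item The neighbors of $o'$ then violate Lemma \ref{lem:second}.
\end{enumerate}

\subsection{Two orbits}
Let $v,u$ be unit vectors with parameters $(x,y)$ and $(x',y')$. Put
$$\alpha_1=\sqrt{xx'},\qquad\alpha_2=\sqrt{yy'},\qquad\alpha=\alpha_1+\alpha_2,\qquad F=\max_{g\in A}\ip{gv}u.$$
Both $\alpha_i$ are concave in $(x,x')$.

\begin{lemma}\label{lem:cover}
Suppose $[j,k],[j',k']\in A$, where the integer vectors are linearly independent and have entries at most $N/2$ in absolute value. Then
$$F\geq\alpha_1\cos\big(\pi\sqrt{j^2+j'^2}/N\big)+\alpha_2\cos\big(\pi\sqrt{k^2+k'^2}/N\big).$$
Furthermore, $F\geq0.6438\,\alpha$ for type $(13,5)$, and for type $(13,3)$ if $x,x'\leq4/5$. For type $(11,3)$ with $x,x'\geq1/7$, we have $F\geq0.583\,\alpha$, and $F\geq0.65\,\alpha$ if $x+x'\leq1$.
\end{lemma}

\begin{proof}
We have $\ip{gv}u=\sum\alpha_i\cos(\theta_i-\phi_i)$ for certain phases $\phi_i$. Choose a random point of the lattice of angles, with mean $(\phi_1,\phi_2)$ and coordinate variances $V_1,V_2$. The function $\cos\sqrt{\min(t,\pi^2)}$ is convex. So for $V_i\leq\pi^2$ and $s=\alpha_1/\alpha$, Jensen's inequality gives
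$$F\geq\alpha_1\cos\sqrt{V_1}+\alpha_2\cos\sqrt{V_2}\geq\alpha\cos\sqrt{sV_1+(1-s)V_2}.$$
Measure variances in units of $(2\pi/N)^2$. Rounding independently along the two given vectors achieves $V_1\leq(j^2+j'^2)/4$ and $V_2\leq(k^2+k'^2)/4$. This proves the first claim. Taking $[2,-3]$ and $[3,2]$ settles type $(13,5)$.

We may instead use barycentric weights in a tiling by lattice triangles. Then $V=sV_1+(1-s)V_2$ is affine in $s$, and is at most the squared circumradius for the norm $sj^2+(1-s)k^2$. Note that $s$ lies between $x$ and $x'$, and that $s\leq1/2$ if $x+x'\leq1$.

For type $(13,3)$, the triangle with sides $[1,3],[4,-1],[3,-4]$ gives $V\leq13/4$ at $s=3/7$ and $s=4/5$, hence in between. For $s\leq3/7$, rounding along its first two sides gives the same bound. For type $(11,3)$, the triangle with sides $[1,3],[3,-2],[4,1]$ gives $V\leq1.97$, $2.2831$ and $11/4$ at $s=1/7$, $1/2$ and $2/3$. For $s\geq2/3$, rounding along its first two sides gives $V\leq11/4$.
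\end{proof}

Table \ref{table:six} applies this to six of the types. The inequalities $t_g,t_h\leq t_0$ confine the parameter $x$ of any neighbor to $I$. The columns $\beta_1,\beta_2$ bound the constants of Lemma \ref{lem:second} for the listed $\ell'$, using $C<1.16$ in the first row and $C<1.22$ in the others. The inequalities $t_g,t_h\leq\beta_2$ confine $x'$ to $J\supset I$. The last column is the bound from Lemma \ref{lem:cover} on $I\times J$.

\begin{table}[h]\small
\begin{tabular}{|c|c|c|c|c|c|c|c|}\hline
type&$g,\ h$&$I$&$\ell'\leq$&$\beta_1\leq$&$\beta_2\leq$&$J$&$F\geq$\\\hline
$(11,2)$&$[1,2],[5,-1]$&$[.16,.29]$&.504&.559&.578&$[.14,.39]$&.563\\
$(16,4)$&$[1,4],[4,0]$&$[.45,.60]$&.585&.618&.664&$[.33,.72]$&.66\\
$(16,6)$&$[3,2],[2,-4]$&$[.48,.78]$&.516&.584&.613&$[.29,.87]$&.60\\
$(17,4)$&$[1,4],[4,-1]$&$[.45,.55]$&.5&.576&.599&$[.39,.61]$&.71\\
$(17,5)$&$[1,5],[3,-2]$&$[.64,.69]$&.5&.576&.599&$[.47,.73]$&.69\\
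$(19,4)$&$[1,4],[5,1]$&$[.38,.44]$&.5&.576&.599&$[.33,.51]$&.71\\\hline
\end{tabular}
\vspace{1ex}
\caption{Estimates for two orbits. In each row, $F>\beta_1$ and $F>t_0$.}\label{table:six}
\end{table}

For the other three types, \eqref{eq:kiss} applied to $[1,q]$ and to the element of the form $[j,1]$ gives
$$I=[.203,.691]\text{ for }(11,3),\quad I=[.278,.549]\text{ for }(13,3),\quad I=[.2114,.7886]\text{ for }(13,5).$$

\begin{lemma}\label{lem:flip}
The group $A$ is transitive on the neighbors of $o$. Some $\tau\in\Gamma$ exchanges $o$ and $o'$.
\end{lemma}

\begin{proof}
Suppose $v,u$ are directions of neighbors in different $A$--orbits. Then $x,x'\in I$ and $F\leq t_0$. This contradicts Table \ref{table:six} for six types. For type $(13,3)$, we have $\alpha>0.96$ and $F>0.6$. For type $(11,3)$, we have $\alpha>0.87$, and $\alpha>0.924$ if $x+x'\geq1$. In both cases $F>0.538>t_0$.

Consider type $(13,5)$. If $G=A$, then $t_0<0.5292$ and $x,x'\in[.218,.782]$, so $\alpha>0.825$ and $F>0.531$. Otherwise, choose coordinates in which $G$ contains complex conjugation. It preserves each $A$--orbit of neighbors, since $F>t_0$ when $x=x'$. These orbits have odd size, so we may take $v$ and $u$ real. Then $\ip{gv}u=\pm\alpha_1\cos\theta_1\pm\alpha_2\cos\theta_2$. For the four choices of signs, use the identity, $[1,5]$, $[5,-1]$, or the average over $[4,-6]$ and $[6,4]$. We obtain $F\geq0.6627\,\alpha\geq0.6627\cdot0.8166>0.54>t_0$.

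This proves transitivity. Now choose $\gamma\in\Gamma$ with $\gamma o=o'$. Then $\gamma^{-1}o=go'$ for some $g\in A$, and $\tau=\gamma g$ is as required.
\end{proof}

\subsection{Common neighbors}
Normalize $v=(\sqrt x,\sqrt y)$, and give $W$ the basis $e_1=(i,0)$, $e_2=(0,i)$, $e_3=(-\sqrt y,\sqrt x)$. For nontrivial $g\in A$, the neighbor $go'$ of $o$ has coordinates
$$\ell_g=1-t_g,\qquad w_g=\big(\sqrt x\sin\theta_1,\ \sqrt y\sin\theta_2,\ \sqrt{xy}\,(\cos\theta_2-\cos\theta_1)\big).$$
Complex conjugation $\sigma$ acts on $W$ as $\mathrm{diag}(-1,-1,1)$, and $\sigma w_g=w_{g^{-1}}$. The element $\tau$ acts on $W$ by an orthogonal map $R$ of determinant $-1$. The neighbor $\tau go'$ of $o'$ has coordinates $(\ell_g,Rw_g)$.

Note that $\tau$ normalizes $E$, and $\tau^2\in E$. If $G=A$, then $E$ is trivial, so $R$ is a reflection or $-1$. Otherwise $E=\{1,\sigma\}$ and $R$ commutes with $\sigma$. Then $R$ is $-1$, or a reflection whose normal is parallel or perpendicular to $e_3$, or a \emph{rotary} map $w\mapsto(\mp w_2,\pm w_1,-w_3)$.

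When $R$ is the reflection with unit normal $n=(n_1,n_2,\nu)$, set
$$a=\sqrt x\,n_1,\qquad b=\sqrt y\,n_2,\qquad z=\sqrt{xy}\,\nu.$$
The two complex coordinates of $n$ have squared lengths $X=(a^2+z^2)/x$ and $Y=(b^2+z^2)/y$, so
\begin{equation}\label{eq:norm}
X+Y=\frac{a^2}x+\frac{b^2}y+\frac{z^2}{xy}=1.
\end{equation}
In this case $\tau$ is the product of the reflections in $n$ and in $e=\sinh\frac D2\,o+\cosh\frac D2\,v$. Hence, on $\RR^{4,1}$,
\begin{equation}\label{eq:trace}
\tr(\tau g)=\tr\,g-2\ip{ge}e-2\ip{gn}n=C-(C+1)t_g+2Y\cos\theta_1+2X\cos\theta_2.
\end{equation}

\begin{lemma}\label{lem:triangle}
If $go'$ is a neighbor of $o'$, where $g\in A$, then $G$ has type $(16,4)$ and $g=[\pm4,0]$.
\end{lemma}

\begin{proof}
The common neighbors of $o$ and $o'$ are the points $go'$ with $t_g=t_0$, and $R$ permutes their vectors $w_g$. For $x\in I$, inspection shows that at most one pair $g^{\pm1}$ has $t_g>1/2$, with the following exceptions. For $N=17$ or $19$, both pairs in Table \ref{table:six} may occur. For type $(16,6)$, both $[2,-4]^{\pm1}$ and $[1,6]^{\pm1}$ may occur. All of these vectors $w_g$ have nonzero third coordinate.

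First, $R$ commutes with $\sigma$. This needs proof only when $G=A$ and $R$ is a reflection. Then $|G|$ is odd, so $\tau$ fixes no orbit point. Thus $R$ and $\sigma$ induce fixed-point-free involutions on a set of two or four vectors, and such involutions commute. For $w$ in this set, both $w-Rw$ and $\sigma(w-Rw)=\sigma w-R\sigma w$ are parallel to $n$. So $n$ is an eigenvector of $\sigma$, as needed.

Second, $R$ preserves each pair $\{w_g,w_{g^{-1}}\}$. When there are two pairs, the absolute values of their third coordinates differ, except for type $(17,4)$. In that case $x=1/2$ and $t_0<0.513$, so $C<1.06$. If $R$ exchanged the pairs, it would be rotary, and would permute all the vectors $w_h$, preserving $\ell_h$. Lemma \ref{lem:second}(1) for $h=[5,3]$ would then give $C\geq|w_h|^2/\ell_h^2>1.18$.

Therefore $R$ is a reflection fixing $e_3$. After replacing $\tau$ by $\sigma\tau$ if necessary (which only happens when $\sigma\in G$), it exchanges $w_g$ and $w_{g^{-1}}$. So $X:Y=x\sin^2\theta_1:y\sin^2\theta_2$. The element $\tau g$ cyclically permutes $o$, $o'$, $g^{-1}o'$. Its cube lies in $E$ and fixes $g^{-1}o'$, so it is trivial.

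If $\tau g$ is a rotation, then $\tau$ and $\tau g$ have $3$--dimensional fixed spaces in $\RR^{4,1}$. They share a nonzero fixed vector, which is not a multiple of $o$. So $g$ is a rotation, which is the stated exception.

Otherwise both angles of $\tau g$ are $2\pi/3$, and its trace is $-1$. By \eqref{eq:trace},
$$x\sin^2\theta_1\,(1+2\cos\theta_2)+y\sin^2\theta_2\,(1+2\cos\theta_1)=0.$$
Put $T_i=\tan^2(\theta_i/2)$, $\tilde x=x/(1+T_1)$ and $\tilde y=y/(1+T_2)$. The equation becomes $3(\tilde xT_1+\tilde yT_2)=T_1T_2(\tilde x+\tilde y)$, so
$$2C+1=\frac{1+t_g}{1-t_g}=\frac{\tilde x+\tilde y}{\tilde xT_1+\tilde yT_2}=\frac3{T_1T_2}.$$
As $C>1$, we have $|\theta_1|+|\theta_2|<\pi$, and hence $|\theta_1|+|\theta_2|\leq\pi-\pi/19$. Then $T_1T_2\leq\tan^4(\frac\pi4-\frac\pi{76})<0.72$ and $C>1.5$, contradicting Lemma \ref{lem:blich}.
\end{proof}

\subsection{Second neighbors}

\begin{lemma}\label{lem:seven}
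The group $G$ has type $(11,3)$ or $(13,5)$.
\end{lemma}

\begin{proof}
For a type in Table \ref{table:six}, let $f$ be whichever of $g,h$ has smaller $\ell_f$, except that $f=[1,4]$ for type $(16,4)$. Then $\ell_f$ is at most the listed $\ell'$. By Lemma \ref{lem:triangle}, we may apply Lemma \ref{lem:second}(2) to $p=\tau fo'$. Both $g$ and $h$ move the resulting vector $u$. This is clear except for $h=[4,0]$. There $Re_3=\pm e_3$, so the first coordinate of $U$ has real part at least $\sqrt x(\ell_f-y)>0$. Thus $x'\in J$ and $F\leq\beta_1$, contrary to the table.

For type $(13,3)$, argue likewise with $[1,3]$ and $[4,-1]$, for which $\ell_f\leq0.588$. If $\ell_f\leq0.56$, then $\beta_1<0.591$ and $x'\in[.207,.665]$, so $\alpha>0.921$ and $F>0.592$. Otherwise $x\in[.359,.418]$, $\beta_1<0.604$ and $x'\in[.19,.69]$, so $\alpha>0.943$ and $F>0.607$.
\end{proof}

For the last two types, we index $[k,qk]$ by $k\in\ZZ_N$. Lemmas \ref{lem:second}(1) and \ref{lem:triangle} give
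\begin{equation}\label{eq:polar}
\ip{w_j}{Rw_k}\leq C\ell_j\ell_k\qquad\text{for all }j,k\neq0.
\end{equation}
These inequalities are the same for $R=-1$ as for the reflection with normal $e_3$, so we treat $-1$ as that reflection. For a reflection, put $f_k=\ip{w_k}n$. Then $f_{\pm k}=\pm H_k+Z_k$, where
$$H_k=a\sin\theta_1+b\sin\theta_2,\qquad Z_k=z(\cos\theta_2-\cos\theta_1).$$
Since $\ip{w_j}{w_k}=t_{j-k}-t_jt_k$, we can rewrite \eqref{eq:polar} as
\begin{equation}\label{eq:ff}
f_jf_k\geq-m_{j,k},\qquad m_{j,k}=\tfrac12\big(K\ell_j\ell_k-\ell_j-\ell_k+\ell_{j-k}\big).
\end{equation}
Here $K$ is any upper bound for $C+1$, and $\ell_0=0$. In particular, $f_k^2\geq\epsilon_k^2:=\ell_k-K\ell_k^2/2$, which is concave in $x$. We write $\epsilon_k$ for the square root when this is positive.

\begin{proof}[Proof of Theorem \ref{thm:eight}]
By Lemma \ref{lem:seven}, it remains to exclude type $(13,5)$. The map $(z_1,z_2)\mapsto(z_2,\bar z_1)$ normalizes $A$, so we may assume $x\in[.5,.789]$. Take $K=2.174$, and write $s_k=\sin(2\pi k/13)$. Then
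\begin{gather*}
\ell_1=1.7485-1.6340x,\qquad\ell_2=0.8795-0.4475x,\qquad\ell_3=0.4319+0.4475x,\\
H_3+iH_2=(s_3+is_2)(a-ib),\qquad Z_3=-Z_2=0.4475z,\qquad s_2^2+s_3^2=1.6627...
\end{gather*}
Also $C\ell_2\ell_3<0.5048$. If $R$ is rotary, one of $\ip{w_2}{Rw_{\pm3}}$ exceeds $1.66\sqrt{xy}>0.67$, violating \eqref{eq:polar}. So $R$ is a reflection. Since $\epsilon_2>0.433>|Z_2|$, the numbers $f_2$ and $f_{-2}$ have opposite signs.

If $x\geq5/8$, then $\epsilon_1\epsilon_2>0.178$ and $m_{1,\pm2}<0.175$. One of $f_1f_{\pm2}$ is negative, contradicting \eqref{eq:ff}.

Now let $x\leq5/8$, so that $\epsilon_3>0.401$. Put $P=|H_2|$, $Q=|H_3|$ and $r=|Z_2|=\gamma|\nu|$, where $\gamma=0.4475\sqrt{xy}\in[.2166,.2238]$. Then $P\geq0.433+r$ and $Q\geq0.401+r$. Define real numbers $\xi_1,\xi_2$ by
\begin{equation}\label{eq:xi}
\xi_1+i\xi_2=(H_3+iH_2)^2-(s_3+is_2)^2\,\tfrac{x-y}2=(s_3+is_2)^2\big((a-ib)^2-\tfrac{x-y}2\big).
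\end{equation}
Since $0\leq s_2s_3(x-y)<0.2043<2PQ$, the sign of $\xi_2$ is that of $H_2H_3$. Choose $j=\pm2$ and $k=\pm3$ with $f_jf_k=-(P+r)(Q+r)$. For this pair, \eqref{eq:polar} reads
$$|\xi_2|+2r(P+Q)+2r^2\leq C\ell_2\ell_3+\gamma^2<0.555.$$
Hence $|\xi_2|\leq0.555-0.36|\nu|$. It also follows that $2(0.433+2r)(0.401+2r)<0.76$, so $r<0.1$ and $|\nu|<0.47$.

Next, add \eqref{eq:polar} for the pair $(3,-3)$ to \eqref{eq:polar} for $(j,j)$, where $j=\pm2$ has $|f_j|=P-r$. Do the same with $2$ and $3$ exchanged. The two sums give
$$|\xi_1|\leq\tfrac C2(\ell_2^2+\ell_3^2)-\gamma^2-2r\big(\min(P,Q)-r\big)\leq0.462-0.17|\nu|.$$

On the other hand, write $a-ib=\sqrt{1-\nu^2}\,(\sqrt x\cos\psi-i\sqrt y\sin\psi)$. The last factor of \eqref{eq:xi} equals $(1-\nu^2)(\frac12\cos2\psi-i\sqrt{xy}\sin2\psi)-\nu^2\frac{x-y}2$. So $|\xi_1+i\xi_2|\geq0.804-1.014\nu^2$. This concave function of $|\nu|$ exceeds the convex upper bound supplied by the previous two estimates, both at $|\nu|=0$ (where $0.804>0.723$) and at $|\nu|=0.47$ (where $0.58>0.544$). This is a contradiction.
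\end{proof}

\appendix
\section{Cone points of order eleven}\label{sec:eleven}

For type $(11,3)$, we do not obtain a contradiction from the packing inequalities alone. We use them to show that $\tau$ times a power of a generator of $A$ often has a fixed point. The traces of these elliptic elements will then be overdetermined.

\begin{theorem}\label{thm:eleven}
No local group has type $(11,3)$.
\end{theorem}

Suppose $G$ has this type, so that $x\in[.2,.7]$. We take $K=2.114$ in the \emph{cyclic} case $G=A$, and $K=2.16$ in the \emph{dihedral} case $G\neq A$. We have
\begin{align*}
\ell_1&=1.14231-0.98357x,&Z_1&=-0.98357z,&H_1&=0.54064a+0.98982b,\\
\ell_2&=1.95949-1.37491x,&Z_2&=-1.37491z,&H_2&=0.90963a-0.28173b,\\
\ell_3&=0.58458+0.55773x,&Z_3&=0.55773z,&H_3&=0.98982a-0.90963b,\\
\ell_4&=0.15875+1.49611x,&Z_4&=1.49611z,&H_4&=0.75575a+0.54064b.
\end{align*}
We will often contradict \eqref{eq:norm} by showing that $X+Y<1$. This sum is convex in $x$ and in $(a,b,z)$.

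\begin{lemma}\label{lem:mirror}
The map $R$ is a reflection. In the dihedral case, $x>0.32$ and $z=0$. In the cyclic case, $x>0.34$ and
\begin{equation}\label{eq:straddle}
|H_1|\geq\epsilon_1+0.9835|z|,
\end{equation}
where $\epsilon_1>0.343$. If $x\geq0.5$ then $\epsilon_1>0.45$, and if $x\geq0.6$ then $\epsilon_1>0.479$.
\end{lemma}

\begin{proof}
Suppose $R$ is rotary. If $x\geq0.27$, one of $\ip{w_1}{Rw_{\pm3}}$ is at least $1.471\sqrt{xy}+0.548xy>0.76$, whereas $C\ell_1\ell_3<0.75$. If $x\leq0.27$, consider $U=C\ell_4v+Rw_4$. Its second coordinate is
$$U_2=\sqrt y\,\big(0.15875+(C-1)\ell_4\big)\pm0.75575\,i\sqrt x.$$
So $|U_2|^2<0.204$ and $|U|^2<1.236$. For $g=[1,3]$, we get $|U|^2-\ip{gU}U=0.15875|U|^2+0.98357|U_2|^2<0.4$. But Lemma \ref{lem:second}(2) requires at least $1/(C+1)>0.46$.

Thus \eqref{eq:ff} applies. Suppose $x\leq0.32$ in the dihedral case, or $x\leq0.34$ in the cyclic case. Then
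$$\epsilon_4^2>0.196,\qquad\epsilon_3^2>0.134,\qquad m_{4,-4}<0.191,\qquad m_{4,-3}=m_{-4,3}<0.16<\epsilon_3\epsilon_4.$$
So $f_{-3},f_4,f_{-4},f_3$ all have the same sign. This gives $|Z_3|\geq\epsilon_3>0.36$, although $|z|\leq1/2$. The bounds on $x$ follow, and with them the bounds on $\epsilon_1$.

In the dihedral case, $m_{1,4}<0.293$. If $n=e_3$, then $f_1f_4\leq-1.471xy<-0.3$, which is impossible. So $n$ is perpendicular to $e_3$.

In the cyclic case, $m_{1,4}<0.279$ and $m_{1,4}<0.102+\epsilon_1^2$. Hence $m_{1,4}/\epsilon_1<0.664$. If \eqref{eq:straddle} fails, then $f_1$ and $f_{-1}$ have the same sign. Taking $z>0$, we deduce from \eqref{eq:ff} that
$$|Z_1|\geq\epsilon_1+|H_1|,\qquad Z_4+|H_4|\leq m_{1,4}/\epsilon_1.$$
These imply $1.52\,\epsilon_1^2<0.279$, so $x<0.5$. They also confine $(H_1,H_4,z)$ to the tetrahedron with vertices $(0,\pm.144,.348)$ and $(\pm.095,0,.444)$. At these vertices, $(|a|,|b|)$ is at most $(.313,.171)$ and $(.113,.158)$ respectively. So $X+Y<0.96$, a contradiction.

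In both cases we have excluded $n=e_3$, and with it $R=-1$.
\end{proof}

Let $g=[1,3]$. Call $k\in\{1,\dots,5\}$ \emph{good} if $\tau g^k$ fixes a point of $\HH^4$, and \emph{bad} otherwise.

\begin{lemma}\label{lem:good}
At least three indices are good, and they include $\{1,2\}$ or $\{3,4\}$.
\end{lemma}

\begin{proof}
Put $t=\tanh\frac D2$. Any multiple $\xi$ of $(1-g^k)^{-1}n$ satisfies $g^k\xi=\xi-2\ip\xi nn$. If also $\ip\xi v=t$, then $o+\xi$ is orthogonal to $e$, so $\tau g^k$ fixes it. This vector is timelike when $|\xi|<1$. Since $2(1-e^{i\theta})^{-1}=1+i\cot\frac\theta2$, a bad index satisfies
$$\big|a\cot\tfrac{\theta_1}2+b\cot\tfrac{\theta_2}2\big|\leq t\sqrt{X\csc^2\tfrac{\theta_1}2+Y\csc^2\tfrac{\theta_2}2}.$$
After rescaling, this gives $|L_k|\leq t\sqrt{B_k}$, where
\begin{align*}
L_1&=a+0.2544b,&B_1&=1.087X+0.151Y,\\
L_2&=a-0.0924b,&B_2&=1.414X+0.422Y,\\
L_3&=b-0.5569a,&B_3&=0.724X+1.414Y,\\
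L_4&=b+0.1341a,&B_4&=0.105X+1.087Y,\\
L_5&=b+0.3148a,&B_5&=5.795.
\end{align*}
We will also use
\begin{equation}\label{eq:34}
|a|\leq1.448(|L_3|+|L_4|),\quad|b|\leq0.195|L_3|+0.806|L_4|,\quad|H_1|\leq0.591|L_3|+1.581|L_4|.
\end{equation}

\smallskip
\emph{The dihedral case.} Here $t<0.2722$, $a^2=xX$ and $b^2=yY$. Replacing $\tau$ by $\sigma\tau$ exchanges $X$ and $Y$, so we may assume $Y\leq X$. Then $|b|\leq1.458|a|$ and $|a|\geq0.565\sqrt X$. Hence $|L_1|>0.35\sqrt X>t\sqrt{B_1}$ and $|L_2|>0.48\sqrt X>t\sqrt{B_2}$, so $1$ and $2$ are good. Suppose $3$ and $4$ are both bad. If $Y\geq0.08$, then \eqref{eq:34} gives $|b|\leq0.5\sqrt Y$, although $y\geq0.3$. If $Y\leq0.08$, it gives $a^2<0.27$, although $xX>0.29$.

\smallskip
\emph{The cyclic case.} Here $t<0.2323$. For bad indices, $|L_1|,|L_4|\leq0.2422$, $|L_2|,|L_3|\leq0.2763$ and $|L_5|\leq0.5593$. The lemma follows once we exclude three situations.

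(a) \emph{Both $3$ and $4$ are bad.} If $Y\leq0.2$, then \eqref{eq:34} gives $|H_1|<0.33$, contradicting \eqref{eq:straddle}. If $Y\geq0.2$, it gives $|b|\leq0.33\sqrt Y$ and $|H_1|\leq0.164+0.451\sqrt Y$. By \eqref{eq:straddle}, $|z|\leq0.28\sqrt Y$. Then $b^2+z^2<0.19Y<yY$, which is false.

(b) \emph{One of $1,2$ and one of $3,4$ are bad.} Then $|a|\leq0.32$, $|b|\leq0.41$ and $|H_1|\leq0.54$. For the pair $2,3$, these follow from $|L_2|,|L_3|\leq0.2763$ and $L_2^2+L_3^2\leq2.138\,t^2$. For the other pairs, they hold at the vertices of the parallelogram given by the two bounds on $L_k$. By \eqref{eq:straddle}, $|z|\leq0.21$, so $X+Y<0.92$.

(c) \emph{All of $1,2,5$ are bad.} Then $(a,b)$ lies in a hexagon whose vertices are, to four places, $\pm(-.2183,.6280)$, $\pm(.1086,.5251)$ and $\pm(.2672,-.0983)$. At these vertices, \eqref{eq:straddle} bounds $|z|$ by $0.164$, $0.24$ and $0$, through the convex function $\max(|H_1|-0.343,0)/0.9835$. If $x\leq0.5$, this gives $X+Y<0.995$. So $x>0.5$.

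Now $|z|<0.132$ and $X<0.179$, which improves our bounds to $|L_1|\leq0.132$ and $|L_2|\leq0.18$. We may assume $H_1>0.45$. Together with the bound on $L_5$, these inequalities give
$$|a|\leq0.132,\qquad0<b\leq0.599,\qquad H_1\leq0.552.$$
Thus $|z|\leq0.104$, and $|z|\leq0.075$ if $x\geq0.6$. In either case $X+Y<1$ for $x\leq0.62$. So $x>0.62$, and then $m_{1,2}<0.07$ and $X<0.038$. It follows that $L_1\leq0.101$, and that $b^2=yY-z^2>0.531^2$. Hence $H_2<-0.18$, and
$$\tfrac12(f_1f_2+f_{-1}f_{-2})=H_1H_2+Z_1Z_2<-0.479\cdot0.18+0.008<-0.07.$$
This contradicts \eqref{eq:ff}.
\end{proof}

The final step is modeled on the classical use of Galois conjugation to bound the primes dividing the order of a finite linear group. It uses Chebotar\"ev's theorem: for a primitive root of unity $\zeta$ of prime order $p$, every square submatrix of $(\zeta^{jk})_{j,k\in\ZZ_p}$ is invertible. See \cite{Ta} for a proof.

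\begin{proof}[Proof of Theorem \ref{thm:eleven}]
Let $\zeta=e^{2\pi i/11}$, $\eta_k=\zeta^k+\zeta^{-k}$ and $d_k=\tr(\tau g^k)-1$. By \eqref{eq:trace}, there are real numbers $\lambda,\mu$ such that
\begin{equation}\label{eq:d}
d_k=\lambda(\eta_k-2)+\mu(\eta_{3k}-2),\qquad c:=-(\lambda+\mu)=\tfrac{C-1}2\in(0,0.08).
\end{equation}
Fix three good indices as in Lemma \ref{lem:good}. For each of them, $\tau g^k$ has finite order. If this order is divisible by $11$, then the local group at a fixed point has type $(11,3)$, by Theorems \ref{thm:nine} and \ref{thm:eight}. In that case $d_k=\eta_j+\eta_{3j}$ for some $j\neq0$. The remaining $d_k$ are algebraic integers in $[-4,4]$, and lie in $\QQ(\omega)$ for one root of unity $\omega$ of order prime to $11$. We claim that they are rational.

The ratios $(\eta_{3k}-2)/(\eta_k-2)=(\eta_k+1)^2$ are distinct, so $\lambda,\mu\in\QQ(\zeta,\omega)$. Let $\psi$ be an automorphism of this field fixing $\zeta$, and put $\lambda'=\lambda-\psi\lambda$ and $\mu'=\mu-\psi\mu$. For our three indices,
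$$\lambda'(\eta_k-2)+\mu'(\eta_{3k}-2)=d_k-\psi d_k\in\QQ(\omega).$$
These numbers are fixed by the automorphism $\phi$ that fixes $\omega$ and sends $\zeta$ to $\zeta^3$. Hence
$$\lambda'(\eta_k-2)+(\mu'-\phi\lambda')(\eta_{3k}-2)-(\phi\mu')(\eta_{9k}-2)=0.$$
The left side is a combination of seven characters of $\ZZ_{11}$. It vanishes at seven points: the three indices, their negatives, and $0$. By Chebotar\"ev's theorem, $\lambda'=\mu'=0$. So every such $\psi$ fixes the $d_k$, proving the claim.

Consequently, for the three good indices, $d_k$ belongs to the set
$$\mathcal V=\{0,\pm1,\pm2,\pm3,\pm4\}\cup\{\eta_j+\eta_{3j}:1\leq j\leq5\}.$$
The last five numbers are $1.39788$, $-1.08816$, $0.54620$, $0.37279$ and $-3.22871$. Eliminating $\lambda$ from \eqref{eq:d}, we get
$$d_2-(\eta_1+\eta_3)d_1=0.72535\,c\in(0,0.059),\qquad d_3-(\eta_4+\eta_1)d_4=1.05081\,c\in(0,0.085).$$
The first condition has two solutions with $d_1,d_2\in\mathcal V$, and the second has two with $d_3,d_4\in\mathcal V$. Each solution determines all five values:
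\begin{center}\small
\begin{tabular}{|rrrrr|}\hline
$d_1$&$d_2$&$d_3$&$d_4$&$d_5$\\\hline
$0.373$&$0.546$&$-0.126$&$-0.436$&$0.024$\\
$1.398$&$2$&$-0.637$&$-1.886$&$-0.179$\\
$2.044$&$2.878$&$-1.088$&$-3$&$-0.518$\\
$-0.859$&$-1.184$&$0.546$&$1.398$&$0.362$\\\hline
\end{tabular}
\end{center}
No row has three entries in $\mathcal V$. This contradiction proves the theorem, and completes the proofs of Theorems \ref{thm:local} and \ref{thm:main}.
\end{proof}

\end{document}
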